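\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\He}{\mathsf H}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sExt}{\mathcal Ext}

\begin{document}

\title[Geometric Langlands equivalence for the Gaudin model]
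{On the geometric Langlands equivalence and separation of variables
in the $\mathfrak{gl}_N$ Gaudin model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tamely ramified geometric Langlands conjecture for $GL_N$ is proved,
as an equivalence of derived categories, for generic exponents. It follows
that the eigenfunction equations of the $\mathfrak{gl}_N$ Gaudin model with
generic weights form an irreducible system whose variables separate.
\end{abstract}

\maketitle

\section{Introduction}

Sklyanin \cite{Sk} reduced the eigenfunction equations of the
$\mathfrak{sl}_2$ Gaudin model to one ordinary differential equation. For
$\mathfrak{sl}_3$, Mukhin, Schechtman, Tarasov and Varchenko \cite{MSTV} found
separated equations, valid on a diagonal, for the leading term of an
eigenfunction. They left open a product formula for eigenfunctions and the case
of higher rank.

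Frenkel \cite{F1} identified Sklyanin's reduction with a case of the geometric
Langlands correspondence. The strong form of the correspondence predicts much
more. Every system of linear differential equations on the moduli stack of
parabolic bundles should be, in a unique way, a superposition of systems
attached to Fuchsian connections. We prove this for generic exponents, in every
rank and on curves of every genus.

\subsection{}
The two sides are described in Section \ref{sec sides}. Let $X$ be a smooth
connected projective complex curve of genus $g$. Let
$S=\{z_1,\dots,z_n\}\subset X$, $n\geq1$, and $X^\circ=X\setminus S$. Let $N\geq2$
and assume
\begin{equation}\label{range}
N(2g-2)+(N-1)n\ \geq\ 2g .
\end{equation}
For $g=0$ this means $n\geq4$, or $n=3$ and $N\geq3$. For $g>0$ it excludes only
$(g,n,N)=(1,1,2)$.

Let $\la=(\la_{s,a})$, $1\le s\le n$, $1\le a\le N$, be complex numbers whose sum
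is an integer. The {\it resonances} of $\la$ are the numbers
$$
\la_{s,a}-\la_{s,b}\quad(a\neq b),\qquad\quad
\sum_{s=1}^n\sum_{a\in I_s}\la_{s,a}\quad(0<|I_1|=\dots=|I_n|<N).
$$
We call $\la$ {\it generic} if all its resonances are transcendental. Throughout
the paper $\la$ is generic. The curve and the points are arbitrary.

Let $\Conn$ be the variety of rank $N$ logarithmic connections on $(X,S)$ whose
residue at $z_s$ has eigenvalues $\la_{s,1},\dots,\la_{s,N}$, and let $\cL$ be a
universal connection. Let $\Bun^e$ be the stack of bundles of rank $N$ and degree
$e$ with full flags at $S$, with scalar automorphisms removed. Write $D(\Conn)$
for the quasi-coherent derived category, $D_\la(\Bun^e)$ for the derived category
of $\la$-twisted $D$-modules, and
$\He:D_\la(\Bun^{e+1})\to D_\la(\Bun^e\times X^\circ)$ for the Hecke functor of
the vector representation.

\subsubsection{}\label{main}
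{\bf Theorem.} {\it For every $e$ there is a coherent family $\cA^e$ of twisted
$D$-modules on $\Bun^e$, flat over $\Conn$, with the following properties.
\begin{enumerate}
\item[(i)] The functor
$$
\Phi:D(\Conn)\to D_\la(\Bun^e),\qquad \Phi(\cF)=R\Gamma(\Conn,\cF\otimes\cA^e),
$$
is an equivalence. It identifies the bounded coherent subcategories.
\item[(ii)] Every fiber $\cA^e_L$ is an irreducible holonomic module, and
$\He(\cA^{e+1})\cong\cA^e\boxtimes\cL$ as families over $\Conn$.
\item[(iii)] For $e_0=-N(N-1)(2g-2+n)/2$, the complex $\Phi(\cO)$ on $\Bun^{e_0}$
is, up to a shift, the delta-module of one parabolic bundle $E_0$.
\end{enumerate}}

\medskip
This is our main result. Part (iii) plays the role of the Whittaker
normalization.

\subsection{}
For $g=0$, the trivial bundles form an open substack of $\Bun^0$. It is the
product of $n$ flag varieties modulo $PGL_N$. The Gaudin Hamiltonians, including
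the higher ones, are twisted differential operators on it. A choice of their
eigenvalues is a Fuchsian operator $P$ of order $N$. The eigenfunction equations
define a $D$-module $M_P$, which extends naturally to every $\Bun^e$. For $g>0$ the
same construction gives the quantum Hitchin system.

For a complex $M$ on $\Bun^{e_0+m}$, let $\mathsf S(M)$ be the restriction of
$\He^m(M)$ to $\{E_0\}\times(X^\circ)^m$. This is an integral transform which does
not depend on $P$.

\subsubsection{}\label{cor}
{\bf Corollary.} {\it Let $L$ be the connection defined by $P$.
\begin{enumerate}
\item[(i)] For every $P$, the module $M_P$ is irreducible and isomorphic to
$\cA_L$.
\item[(ii)] Up to a shift, $\mathsf S(M_P)\cong L\boxtimes\dots\boxtimes L$.
\item[(iii)] We have $H^0(\Conn,\cO)=\C$, and $H^i(\Conn,\cO)=0$ for $i>0$.
\end{enumerate}}

\medskip
Part (ii) says that the variables separate. The transformed system has one
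equation for each variable, and each equation is given by the same operator $P$.
It is a product formula for the system of equations; polynomial solutions, which
are the subject of \cite{MSTV}, are not studied here.

\subsection{}
For $N=2$, $g=0$, $n=4$, the equivalence is due to Arinkin \cite{A1}, and
Corollary \ref{cor}(iii) to Arinkin and Lysenko \cite{AL}. In that case $\Conn$ is
a surface. Its irregular degenerations are treated in \cite{AF}. A Betti
equivalence for rank two and three points is proved in \cite{NY}, and eigensheaves
for rank two and five points are constructed in \cite{DP}.

The unramified conjecture was proved by Gaitsgory, Raskin and their collaborators
\cite{GLC}. With tame ramification, F{\ae}rgeman \cite{Fa} constructed the spectral
action and Hecke eigensheaves. Shen \cite{Sh} proved an equivalence in positive
characteristic over an open part of the Hitchin base. For the analytic version of
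the problem and its relation to Sklyanin's method, see \cite{EFK,AT}. We know of
no earlier proof of the equivalence (i) in characteristic zero when $N\geq2$,
$n\geq1$ and $\dim\Conn>2$.

\subsection{}
Our method is reduction modulo $p$, explained in Section \ref{sec p}. A twisted
$D$-module becomes a sheaf on a space of Higgs bundles with residues $\la^p-\la$.
For generic $\la$ all their spectral curves are integral. Hence Arinkin's
autoduality of compactified Jacobians \cite{A2} applies over the whole Hitchin
base.

The description of the correspondence in characteristic $p$ goes back to
Bezrukavnikov and Braverman \cite{BB}. Groechenig \cite{Gr} combined it with
\cite{A2}. Bezrukavnikov and Travkin \cite{BT} used it to construct eigensheaves of
opers in characteristic zero. For supports modulo $p$, see \cite{Ko,Bi}.

\subsection{}
In Section \ref{sec kernel}, we construct $\cA$. Over the generic point of $\Conn$
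it is a Gaudin system with $\frac12\dim\Conn$ additional vector representations. A
double dual extends it to all of $\Conn$, and the reduction of this extension is
Arinkin's sheaf.

An equivalence modulo $p$ does not by itself give one in characteristic zero,
since neither $\Conn$ nor $\Bun^e$ is proper. Section \ref{sec finite} contains the
two results which replace properness. The theorem and the corollary are proved in
Section \ref{sec proof}. As in \cite{A1}, the main point is that the integral of
$\cA^\vee\boxtimes\cA$ over $\Conn$ is the delta-module of the diagonal.

\subsection{}
The method needs resonances which do not reduce into $\mathbb F_p$. In particular,
it gives nothing for unipotent local monodromy. We also do not treat other groups.

\section{Parabolic bundles, connections, and the Gaudin model}\label{sec sides}

\subsection{Connections}
Set
$$
d\ =\ N^2(g-1)+1+nN(N-1)/2 .
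$$
Shifting the $\la_{s,a}$ by integers changes neither side of Theorem \ref{main}. We
normalize $\sum\la_{s,a}=-N^2(g-1)-1$. Then the bundles in $\Conn$ have degree
$N^2(g-1)+1$, which is prime to $N$.

The degree of a proper subconnection would be minus a resonance. So every
$L\in\Conn$ is irreducible. Distinct points of $\Conn$ stay non-isomorphic on
$X^\circ$, since no $\la_{s,a}-\la_{s,b}$ with $a\ne b$ is an integer. The space
$\Conn$ is smooth, quasi-projective and symplectic, of dimension $2d$, see
\cite{In}. We trivialize its canonical bundle.

\subsection{Higgs bundles}\label{higgs}
Let $\nu=(\nu_{s,a})$ have sum zero and nonzero resonances. Let $B$ be the affine
space of spectral curves of degree $N$ in the total space of $K_X(S)$ which pass
through all points $(z_s,\nu_{s,a})$. It is a torsor under
$$
B_0\ =\ \bigoplus_{i=1}^N H^0\bigl(X,K_X^i((i-1)S)\bigr),\qquad\dim B_0=d .
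$$
Each curve $C_b$, $b\in B$, has arithmetic genus $d$. It is \'etale over $S$, hence
reduced. It is irreducible, since the trace over a proper component would be a
$1$-form whose residues add up to a resonance. By \eqref{range}, the bundle
$K_X^N((N-1)S)$ has no base points. So in characteristic zero the generic $C_b$ is
smooth.

Let $\Higgs$ be the space of pairs $(E,\varphi:E\to E\otimes K_X(S))$ of degree $e$
with residue eigenvalues $\nu$. By \cite{BNR}, it is the compactified Jacobian of
the family $C_b$; we write $F$ for the spectral sheaf of $(E,\varphi)$. The Hitchin
map $h:\Higgs\to B$ is proper and flat, with integral fibers of dimension $d$, see
\cite{AIK}. Thus $\Higgs$ is irreducible of dimension $2d$.

\subsection{Parabolic bundles}\label{bun}
Let $\ell_{s,a}$ be the graded pieces of the flag at $z_s$. We remove scalars by
including a trivialization of $\ell_{1,1}$ in the definition of $\Bun=\Bun^e$. This
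is a smooth irreducible stack of dimension $d$. Its cotangent bundle twisted by
$\bigotimes\ell_{s,a}^{\nu_{s,a}}$ is $\Higgs$. The points of $\Higgs$ have no
automorphisms, so $\Higgs$ is smooth.

The fiber of $\Higgs$ over $E\in\Bun$ is nonempty if and only if the character of
$\operatorname{Lie}\Aut E$ defined by $\nu$ is zero. This happens exactly when the
parabolic bundle $E$ is indecomposable. Then $\Aut E$ is unipotent, and the fiber
is an affine space of dimension $d+\dim\Aut E$. In particular, the indecomposable
bundles form a bounded family.

Let $W_a$ be the locus of indecomposable $E$ with $\dim\Aut E=a$. By Riemann--Roch,
direct sums of parabolic bundles of ranks $r$ and $N-r$ have codimension at least
$r(N-r)(2g-2+n)>0$. So the generic bundle is indecomposable. Since $\Higgs$ is
irreducible of dimension $2d$, it follows that $W_0$ is dense and
\begin{equation}\label{small}
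\dim W_a\ <\ d-a\qquad\text{for } a>0 .
\end{equation}

\subsection{Twisted $D$-modules}
The category $D_\la(\Bun)$ is defined by the twisting
$\bigotimes\ell_{s,a}^{\la_{s,a}}$. We use the formalism of \cite{DG}.

\subsubsection{}\label{compact}
{\bf Lemma.} {\it Restriction to an open substack containing all indecomposable
bundles does not change $D_\la(\Bun)$. Bounded coherent complexes are compact
objects of this category.}

\begin{proof}
Let $E$ be decomposable. A subgroup $\Gm\subset\Aut E$ which scales a summand acts on
the twisting with a weight equal to a resonance. This is not an integer, so every
twisted complex has zero fiber at $E$. The same holds over every extension of
$\C$. Hence a complex supported on decomposable bundles is zero, which proves the
first claim.

We may now assume that $\Bun$ is of finite type. For coherent $M$, the complex
$\RHom(M,M')$ is the de Rham cohomology of the untwisted complex
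$\mathbb DM\otimes^!M'$. Stratify $\Bun$ so that each stratum consists only of
decomposable or only of indecomposable bundles. Strata of the first kind contribute
zero. On the others the automorphism groups are unipotent, so de Rham cohomology
commutes with colimits \cite[Section 10]{DG}.
\end{proof}

\subsubsection{}
Accordingly, we replace $\Bun$ by a large open substack $[Y/G]$ of finite type.
Here $Y$ is the smooth scheme of bundles trivialized, compatibly with the flags,
along a thickening of $S$. The group $G$ is connected, and $\la$ is a character of
its Lie algebra $\g$. A twisted $D$-module is a $G$-equivariant $D_Y$-module on which
the two actions of $\g$ differ by $\la$. A {\it family} over a scheme $T$ is such a
module over $\cO_T\otimes D_Y$.

The functor $\He$ is defined by the correspondence of pairs $E\subset E'$ with
$E'/E$ of length one at $x\in X^\circ$. Its projections to $(E,x)$ and $(E',x)$ are
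smooth and proper, and it lifts to the schemes $Y$.

\subsection{Gaudin systems}
Fix $K_X^{1/2}$. Let $\mathbf x\subset X^\circ$ be a set of $m$ points. Let $\la'$ be
an integer shift of $\la$ with sum $nN(N-1)/2-m$. For $m=d$ we take $\la'=\la$.

Let $\Op_{\mathbf x}$ be the scheme of monic Fuchsian operators
$P:K_X^{(1-N)/2}\to K_X^{(1+N)/2}$ of order $N$ with the following singularities.
At $z_s$ the exponents are $\la'_{s,a}$. At the points of $\mathbf x$ the exponents
are $0,1,\dots,N-2,N$, and all solutions are holomorphic. The $D$-module defined by
$P$ extends to a connection on $X^\circ$. This gives a map
$\Op_{\mathbf x}\to\Conn$.

\subsubsection{}\label{BD}
{\bf Theorem} (Beilinson--Drinfeld). {\it There is a vector bundle
$V_{\mathbf x}$ of rank $N^m$ on each $\Bun^e$ such that $\C[\Op_{\mathbf x}]$ acts
canonically by endomorphisms on the induced twisted module
$M_{\mathbf x}=D\otimes V_{\mathbf x}$. Over $X^\circ\setminus\mathbf x$ there is an
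isomorphism $\He(M_{\mathbf x})\cong M_{\mathbf x}\boxtimes\cL$ of families over
$\Op_{\mathbf x}$.}

\medskip
The module $M_{\mathbf x}$ is the localization, at the critical level, of Verma
modules placed at $S$ and Weyl modules of the vector representation placed at
$\mathbf x$. Up to a line bundle, $V_{\mathbf x}=\bigotimes_{x\in\mathbf x}E_x$. The
Hecke property is proved in \cite[Section 5]{BD} by a local computation with the
vacuum module at the moving point, in which the other insertions play no role. For
the formulation with insertions, see \cite[Section 9]{F3} and \cite{F2,Fa}. The
action of the center on Weyl modules is described in \cite{FG}.

We fix all signs so that the theorem holds as stated; the opposite convention
replaces connections by their duals. For $m=0$, the fiber of $M_\emptyset$ at
$P\in\Op_\emptyset$ is the module $M_P$ of the introduction.

\section{Reduction modulo $p$}\label{sec p}

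\subsection{Conventions}
Any finite collection of our varieties, coherent modules and morphisms is defined
over a finitely generated domain $R$ of characteristic zero. A {\it reduction} is a
base change to an algebraically closed field of characteristic $p$ under which no
resonance goes to $\mathbb F_p$.

Reductions are dense in $\operatorname{Spec}R$. Indeed, after localization $R$ is
flat over the polynomial ring $\Z[\alpha]$ for each resonance $\alpha$. Then
$\alpha^p-\alpha$ is not a zero divisor in $R/p$.

Statements about reductions are meant outside a proper closed subset of
$\operatorname{Spec}R$. Generic freeness holds for coherent $\cO_T\otimes D_Y$-modules,
by passing to a good filtration. Hence kernels, cokernels, $\sExt$ and
$\mathcal Tor$ commute with reduction, as do smooth inverse images and proper direct
images. A coherent module with zero reductions is zero.

After reduction, $\Higgs$ and $B$ refer to the Frobenius twist $X^{(1)}$ and to
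$\nu=\la^p-\la$. The resonances of this $\nu$ are nonzero. So Section \ref{higgs}
applies, and for large $p$ the generic spectral curve is smooth.

\subsection{Supports}
In characteristic $p$, the sheaf $D_Y$, without divided powers, is an Azumaya
algebra on $T^*Y^{(1)}$, see \cite{BMR}. The support in $T^*Y^{(1)}$ of the
reduction of a coherent module is its {\it $p$-support}. The {\it multiplicity} of a
component is the length of the module at the geometric generic point of that
component. For a complex, we add the multiplicities of the cohomology modules.

On a twisted module, the central element $\xi^p-\xi^{[p]}$, $\xi\in\g$, acts by
$\la(\xi)^p-\la(\xi^{[p]})$. So the module lives on the level set
$\widetilde\Higgs$ of the moment map, which is a $G^{(1)}$-torsor over $\Higgs$. We
describe $p$-supports by their images in $\Higgs$. The induced module $D\otimes V$
has $p$-support $\Higgs$ and multiplicity $p^d\operatorname{rk}V$, as one sees over
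$W_0$.

\subsubsection{}\label{simple}
{\bf Lemma.} {\it Let $M$ be a bounded coherent complex of $D$-modules on a smooth
scheme of dimension $r$ over a field of characteristic zero. Suppose that its
$p$-supports are irreducible, of dimension $r$ and multiplicity one. Then $M$ is an
irreducible holonomic module placed in one degree.}

\begin{proof}
For large $p$, the $p$-support of a module has the dimension of its characteristic
variety \cite{Bi}. So the cohomology of $M$ is holonomic. By Bernstein's inequality,
each composition factor contributes at least one to the multiplicity.
\end{proof}

In particular, the lemma applies to a twisted module whose $p$-support is a fiber of
$h$ with multiplicity one. We say that such a module is {\it of rank one}.

\subsection{The $p$-curvature}
The characteristic polynomial of the $p$-curvature descends to $X^{(1)}$, see
\cite{LP}. The residues of the $p$-curvature have eigenvalues $\la^p-\la$. We get a
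map $h_p:\Conn\to B$. Let $\bar J\to B$ be the compactified Jacobian of degree zero,
and $J\subset\bar J$ the locus of line bundles.

\subsubsection{}\label{local}
{\bf Lemma} (cf. \cite{Gr,Sh}). {\it \'Etale locally on $B$, the map $h_p$ has a
section $L_0$ such that $F\mapsto F\otimes_{\cO_{C_b}}L_0$ is an isomorphism
$\bar J\to\Conn$.}

\begin{proof}
By the Cayley--Hamilton theorem, a connection over $b$ is a sheaf on $C_b$. Away
from $S$ it is a torsion-free module of multiplicity one over the Azumaya algebra
$D_X|_{C_b}$. \'Etale locally near $z_s$, the $p$-curvature splits it into $N$
connections of rank one. These have residues $\la_{s,a}$ and prescribed
$p$-curvatures. Such connections of rank one exist \'etale locally. By Cartier
descent, any two of them differ by a line bundle on the corresponding branch of
$C_b$.

Thus the objects which are locally free on $C_b$ form a $\Gm$-gerbe on $C_b$. Any
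object is locally the tensor product of one of them with a torsion-free sheaf of
rank one. The stack of trivializations of the gerbe is smooth over $B$, because
$H^2(C_b,\cO)=0$. Its fibers are nonempty, because $H^2(C_b,\Gm)=0$. So it has
\'etale local sections. Twisting by a point of $C_b$ changes the degree by $p$,
and the residues determine the degree modulo $p$. Hence the section can be given the
required degree.
\end{proof}

It follows that $\Conn$ is irreducible after reduction, and therefore over $\C$.

\subsection{The Hecke functor}
After reduction, $\He(M)$ is a complex on $\Higgs\times T^*X^{\circ(1)}$.

\subsubsection{}\label{hecke}
{\bf Lemma} (cf. \cite{BB}). {\it
\begin{enumerate}
\item[(i)] If $(F,c)$ lies in the support of $\He(M)$, then $c\in C_{h(F)}$, and the
support of $M$ meets the fiber of $h$ through $F$.
\item[(ii)] Consider the open set where $C_{h(F)}$ is \'etale over the image of $c$ in
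$X^{(1)}$. There $\He$ is the inverse image under $(F,c)\mapsto F(c)$, followed by a
Morita equivalence.
\item[(iii)] In characteristic zero, if $M$ is of rank one, then $\He(M)$ is an
irreducible holonomic module.
\end{enumerate}}

\begin{proof}
Up to Morita equivalences, inverse and direct images of $D$-modules in characteristic
$p$ are the operations on coherent sheaves given by the cotangent correspondences
\cite[Section 3]{BB}. For $\He$ they are as follows. Pull $M$ back to the space of
Higgs bundles $(E',\varphi)$ with a point $x$ and a hyperplane in $E'_x$. The
hyperplane defines $E\subset E'$. Take the derived restriction to the locus where
$\varphi(x)$ preserves the hyperplane. Map this locus to $\Higgs\times T^*X^{(1)}$ by
$\varphi|_E$ and the eigenvalue of $\varphi(x)$ on $E'/E$.

This gives (i). If $\varphi(x)$ has distinct eigenvalues, the locus is cut out
transversally in the projective space of hyperplanes, and the last map is a closed
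embedding. This gives (ii). In (iii), the $p$-support lies in the irreducible set
$h^{-1}(b)\times C_b$ by (i), and has multiplicity one by (ii). Now apply Lemma
\ref{simple}.
\end{proof}

\subsection{The Poincar\'e sheaf}
\subsubsection{}\label{arinkin}
{\bf Theorem} (\cite{A2}). {\it Consider a family of integral projective curves of
arithmetic genus $d$, with planar singularities, over a smooth base $B$ of
characteristic zero. The Poincar\'e bundle on $J\times_B\bar J\cup\bar J\times_BJ$
extends to a maximal Cohen--Macaulay sheaf $\cP$ on $\bar J\times_B\bar J$, flat over
both factors. The transform with kernel $\cP$ is an equivalence. The direct image of
$\cP^\vee\boxtimes\cP$ along the common factor is a line bundle on the diagonal,
placed in degree $d$.}

\medskip
Apply this to the family of all curves $C_b$, with $\nu$ as an additional parameter.
The base is of finite type, and the assertions concern coherent sheaves and proper
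maps. Hence they also hold after reduction.

\section{Separated variables and the kernel}\label{sec kernel}

\subsection{Operators with $d$ apparent singularities}
Let $T$ be the variety of $d$-element subsets of $X^\circ$, and $U\to T$ the family of
the schemes $\Op_{\mathbf x}$. The coordinates $(x_j,\pi_j)$ in the next proof are the
separated variables of a connection, cf. \cite{DM}.

\subsubsection{}\label{opers}
{\bf Lemma.} {\it The scheme $U$ is integral, and $U\to\Conn$ is birational. After
reduction, $(\mathbf x,h_p):U\to T\times B$ is finite and flat of degree $N^dp^d$.}

\begin{proof}
Order the points of $\mathbf x$, and let $t$ be a coordinate at $x_j$. The Wronskian
of $P$ has a simple zero at $x_j$. Therefore
$$
P=\p^N+\sum_{i=1}^N\Bigl(\frac{r_{j,i}}t+c_{j,i}+O(t)\Bigr)\p^{N-i},
\qquad r_{j,1}=-1 .
$$
The operators with such poles and with exponents $\la$ at $S$ form an affine space.
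Its coordinates are the $r_{j,i}$ with $i\geq2$, and $b=(b_1,\dots,b_N)\in B_0$.
Indeed, $H^1(K_X^i((i-1)S))=0$ for $i\geq2$, and for $i=1$ the obstruction vanishes
by the normalization of $\la$.

Consider the coefficients of $t^0$ and $t^1$ in $tPu$. They are two linear forms in
$u(0),\dots,u^{(N-1)}(0)$. All solutions are holomorphic if and only if the second
form is a multiple of the first. That is,
\begin{equation}\label{nolog}
r_{j,i+1}+c_{j,i}=\pi_j\,r_{j,i},\qquad i=1,\dots,N,\qquad r_{j,N+1}=0,
\end{equation}
for some $\pi_j$. Give $\pi_j$, $b_i$, $r_{j,i}$ the weights $1$, $i$, $i-1$. Then
$c_{j,i}$ is $b_i(x_j)$ plus terms of lower weight. The equations with $i<N$ express
the $r_{j,i}$ in terms of $b$ and $\pi$. The remaining $d$ equations have leading terms
\begin{equation}\label{lead}
\pi_j^N+b_1(x_j)\pi_j^{N-1}+\dots+b_N(x_j),\qquad j=1,\dots,d .
\end{equation}
These form a regular sequence. So the weights define a flat degeneration of $U$ to the
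space $U_0$ of spectral curves $C$, given by $b\in B_0$, with $d$ marked points
$(x_j,\pi_j)$. The space $U_0$ is finite and flat of degree $N^d$ over $T\times B_0$.

By \eqref{range}, some $b_N$ has a simple zero at $z_1$ as a section of $K_X(S)^N$. By
Eisenstein's criterion, the generic curve $C$ is then geometrically integral. Hence
$U_0$ is integral, and so is $U$.

A point of $U$ is the same as a connection $L\in\Conn$ with a section $\sigma$ of
$L\otimes K_X^{(1-N)/2}$, taken up to a scalar, whose Wronskian has simple zeros, none
of them in $S$. This bundle has Euler characteristic one. At $x_j$ it is generated by
$\sigma,\dots,\p^{N-1}\sigma$ and $t^{-1}\sum_ir_{j,i}\p^{N-i}\sigma$. So at the generic
point of $U_0$ it degenerates to the direct image of $\cO_C(\sum_j(x_j,\pi_j))$. For $d$
general points on an integral curve of arithmetic genus $d$, this line bundle has
$h^0=1$. By semicontinuity, $h^0=1$ on a dense open subset of $U$. On that subset
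$U\to\Conn$ is an open embedding.

Finally, the leading terms of the characteristic polynomial of the $p$-curvature are
the $b_i^p$, see \cite{LP,BT}. By \eqref{lead}, the coordinate ring of $U_0$ is locally
free of rank $N^dp^d$ over $\cO_T[b^p]$. Lifting a homogeneous basis proves the last
claim.
\end{proof}

\subsection{The generic fiber}
Apply Theorem \ref{BD} to the generic point of $T$. We get a coherent family $M$ over
the part of $U$ lying over a dense open subset of $T$. Let $A$ be its generic fiber. By
Lemma \ref{opers}, it is a twisted module over the field $\C(\Conn)$. Let $L_\eta$ be the
generic connection.

\subsubsection{}\label{generic}
{\bf Lemma.} {\it The $p$-support of $M$ is $\Higgs\times_BU$, with multiplicity one. The
module $A$ is of rank one, and $\He(A)\cong A\boxtimes L_\eta$ over all of $X^\circ$.}

\begin{proof}
Let $(F,L)$ be in the $p$-support of $M$. Then $(F,c,L)$ is in that of $M\boxtimes\cL$ for
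almost all $c\in C_{h_p(L)}$. By Theorem \ref{BD} and Lemma \ref{hecke}(i), these points
$c$ lie on $C_{h(F)}$. Hence $h(F)=h_p(L)$.

The scheme $\Higgs\times_BU$ is integral, since it is flat over $U$ with integral fibers.
It has degree $N^dp^d$ over $\Higgs\times T$. The direct image of $M$ to $T$ is
$D\otimes V_{\mathbf x}$, which has multiplicity $N^dp^d$. So $M$ has multiplicity one.

By generic flatness, $A$ is of rank one. Thus $\He(A)$ is irreducible by Lemma
\ref{hecke}(iii), and $A\boxtimes L_\eta$ is irreducible by Lemma \ref{simple}. Their
restrictions to $X^\circ\setminus\mathbf x$ are isomorphic and nonzero. So the two modules
are isomorphic.
\end{proof}

\subsection{The kernel}
For a coherent family $M$ over $\Conn$, set
$$
M^\vee=\sExt^{\dim Y}_{\cO\otimes D_Y}(M,\cO\otimes D_Y),
$$
viewed as a left module with the opposite twisting. Choose a coherent subfamily
$\cA'\subset A$ over $\Conn$ with generic fiber $A$. Define
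$$
\cA=(\cA')^{\vee\vee} .
$$
Since $A$ is holonomic, the generic fiber of $\cA$ is again $A$.

\subsubsection{}\label{kernel}
{\bf Theorem.} {\it The reduction of $\cA$ is a sheaf on $\widetilde\Higgs\times_B\Conn$.
\'Etale locally on $B$, it is the tensor product of the inverse images of $\cP$, of a line
bundle on $\Conn$, and of a splitting bundle for $D_Y$ on $\widetilde\Higgs$.}

\begin{proof}
Put $Z=\Higgs\times_B\Conn$. By Lemma \ref{local}, it is \'etale locally
$\bar J\times_B\bar J$. It is an integral local complete intersection. It is smooth along
$J\times_B\bar J\cup\bar J\times_BJ$, whose complement has codimension at least two. So $Z$
is normal.

Locally on $\Conn$ there is a nonzero function $f$ with $\cA'[f^{-1}]=M[f^{-1}]$.
Multiplication by $f$ is injective on $\cA'$, and stays injective after reduction. So the
$p$-support of $\cA'$ is the closure of that of $M[f^{-1}]$. By Lemma \ref{generic}, it is
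$Z$, with multiplicity one. Its codimension in $T^*Y^{(1)}\times\Conn$ is $\dim Y$.

The operation $\vee$ commutes with reduction. Under a local splitting of $D_Y$, it becomes
the usual dual of a coherent sheaf of this codimension. Hence the reduction of $\cA$ is
pure, satisfies Serre's condition $S_2$, and has multiplicity one. So it is locally a
splitting bundle times a reflexive sheaf of rank one on $\widetilde\Higgs\times_B\Conn$.

Pass to a connected \'etale neighborhood in $B$ over which $\Higgs$ and $\Conn$ are
identified with $\bar J$. Let $W$ be the restriction of $\cA$ to the section $L_0$. Since
$Z$ is smooth along this section, $W$ is a splitting bundle on $\widetilde\Higgs$. Then
$$
\cA=W\otimes\cQ,\qquad \cQ=\sHom_{D_Y}(W,\cA).
$$
The sheaf $\cQ$ is $G$-equivariant. The Lie algebra $\g$ acts on $W$ and $\cA$ by the same
elements of $D_Y$, so it acts trivially on $\cQ$. Hence $\cQ$ is $G^{(1)}$-equivariant and
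descends to a reflexive sheaf of rank one on $Z$.

Let $b$ be a geometric generic point of $B$ with values in an uncountable field. The curve
$C=C_b$ is smooth. Identify $\operatorname{Pic}^0(J_b)$ with $J_b$ by restriction along the
Abel map. Then $L\mapsto\cQ_L$ is an endomorphism $\phi$ of $J_b$.

The isomorphism of Lemma \ref{generic} specializes to all $L$ in a dense open subset of
$J_b$. Take two such points $L,L'$, and compare the homomorphisms
$\He(\cA_L)\to\He(\cA_{L'})$ with the homomorphisms
$\cA_L\boxtimes L\to\cA_{L'}\boxtimes L'$. By Lemma \ref{hecke}(ii), the line bundles
$\phi(L'-L)$ and $L'-L$ become isomorphic on $C^\circ$. Here $C^\circ$ is the complement in
$C$ of the fibers over $S$ and over the branch points. So on a dense open set the
endomorphism $\phi-1$ takes values in the countable group of classes of divisors supported
on $C\setminus C^\circ$. It follows that $\phi=1$.

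Thus, on the generic fiber of $Z\to B$, the sheaf $\cQ$ is $\cP$ times a line bundle from
$\Conn$. This line bundle extends to the smooth variety $\Conn$. All fibers of $Z\to B$ are
integral, so a Weil divisor which misses the generic fiber comes from $B$. Since $\cQ$ and
$\cP$ are reflexive, the theorem follows.
\end{proof}

\subsubsection{}\label{part ii}
{\it Proof of Theorem \ref{main}(ii).}
By Theorems \ref{arinkin} and \ref{kernel}, the reduction of $\cA$ is Cohen--Macaulay and
flat over $\Conn$. So $\cA^\vee$ is the only nonzero $\sExt$ of $\cA$. Moreover, the derived
fiber $\cA_L$ at any field-valued point $L$ is a module of rank one. It is irreducible and
holonomic by Lemma \ref{simple}.

A bounded coherent complex of families whose derived fibers all lie in degree zero is a
flat family. This follows from generic freeness by Noetherian induction on the base. Hence
$\cA$ and $\cA^\vee$ are flat. By Lemma \ref{hecke}(iii), so is $\He(\cA)$.

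Now $M_1=\He(\cA^{e+1})$ and $M_2=\cA^e\boxtimes\cL$ are flat families with irreducible
fibers, and their generic fibers are isomorphic. Localize at a prime divisor of $\Conn$ with
equation $t$. The two lattices are commensurable, and $M_2\neq tM_2$. So, after
multiplication by a power of $t$, we have $M_1\subset M_2$ and $M_1\not\subset tM_2$. Then
$M_1\to M_2/tM_2$ is onto. Since $M_2/M_1$ is killed by a power of $t$, we get $M_1=M_2$.

Thus $M_1$ and $M_2$ differ by a line bundle on $\Conn$ outside a subset of codimension two.
By flatness, the isomorphism extends over that subset. Starting from any one degree, we
twist the families $\cA^e$ successively to remove these line bundles. \hfill$\square$

\section{Two substitutes for properness}\label{sec finite}

\subsection{Integration over the space of connections}
\subsubsection{}\label{finite}
{\bf Theorem.} {\it Let $Y_1$ be smooth, and let $\cG$ be a coherent
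$\cO_{\Conn}\otimes D_{Y\times Y_1}$-module. Suppose that its $p$-supports lie over
$\widetilde\Higgs\times_B\Conn$. Then the $D$-modules $H^i(\Conn,\cG)$ are coherent, and
their formation commutes with reduction.}

\begin{proof}
Let $\Hod$ be the moduli space of stable logarithmic $\hbar$-connections on $(X,S)$ of rank
$N$ and degree $N^2(g-1)+1$, with arbitrary $\hbar$ and arbitrary residues. It is
quasi-projective \cite{Si}. It is smooth, since the obstruction space is dual to the space
of horizontal endomorphisms vanishing on $S$. The variety $\Conn$ is closed in the fiber
$\hbar=1$. The fiber $\Hod_0$ over $\hbar=0$ consists of Higgs bundles, and its Hitchin map is
proper \cite{Ni}. The group $\Gm$ rescales $(\hbar,\nabla)$. By semistable reduction
\cite{La}, every orbit has a limit at $0$.

Fix an affine open $V\subset Y\times Y_1$, and let $D_\hbar$ be the Rees algebra of $D_V$,
with $\deg\hbar=1$. Using the $\Gm$-action, extend $\cG$ to a graded coherent module
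$\cG_\hbar$ over $\cO_{\Hod}\otimes_{\C[\hbar]}D_\hbar$ without $\hbar$-torsion. Then
$\cG_0=\cG_\hbar/\hbar\cG_\hbar$ is a coherent sheaf on $\Hod_0\times T^*V$. Define all these
objects over a regular ring $R$.

{\it The support of $\cG_0$ is proper over $T^*V$.}
The reduction of $\cG_\hbar$ has no $\hbar$-torsion. So its support over the center of
$D_\hbar$ is the closure of the part where $\hbar\neq0$. On that part, the covector on $Y$ is
a Higgs field, and its characteristic polynomial equals that of the $p$-curvature of
$\nabla$. These are closed conditions. At $\hbar=0$ the $p$-curvature is the $p$-th power of
the Higgs field $\nabla$. So on the support of $\cG_0$ the covector on $Y$ is a Higgs field
with the same characteristic polynomial as $\nabla$. This holds for a dense set of reductions,
hence over a localization of $R$. The claim now follows from the properness of the Hitchin
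map.

{\it The grading of $H^i(\Hod,\cG_\hbar)$ is bounded below.}
Take a good filtration of $\cG_\hbar$ by the order of differential operators. The associated
graded module is an equivariant coherent sheaf $\cF$ on $\Hod\times T^*V$, and it suffices to
prove the claim for $\cF$. All limits at $0$ exist on this smooth variety. So it is filtered by
finitely many Bia{\l}ynicki-Birula cells. Let $\Sigma$ be a cell and $\mathsf N$ its normal
bundle. The local cohomology of $\cF$ along $\Sigma$ is filtered, up to a shift, by the
complexes
$$
\cF|^{L}_\Sigma\otimes\det\mathsf N\otimes\operatorname{Sym}^k\mathsf N,\qquad k\geq0 .
$$
The cell is an affine bundle over its fixed locus, and functions on it have nonnegative
degrees. Over the fixed locus, $\mathsf N$ has positive degrees, and the perfect complex $\cF$
has finitely many degrees. This gives a lower bound independent of $k$.

Put $H=H^i(\Hod,\cG_\hbar)$. The module $H/\hbar H$ embeds in $H^i(\Hod_0,\cG_0)$. By the first
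claim, it is finitely generated over $R[T^*V]$. By the second claim and the graded Nakayama
lemma, $H$ is finitely generated over $D_\hbar$. Setting $\hbar=1$, we see that
$H^i(\Conn_R,\cG_R)$ is finitely generated over $D_{V,R}$. By generic freeness, these modules
and $\cG_R$ become flat over a localization of $R$. Then cohomology commutes with base change.
\end{proof}

\subsection{The diagonal}
Let $\Delta:\Bun\to\Bun\times\Bun$ be the diagonal, and $\omega$ the dualizing complex of $\Bun$.
The twisting $(-\la,\la)$ is canonically trivial along $\Delta$. The complex $\Delta_*\omega$ is
the kernel of the identity functor of $D_\la(\Bun)$. In the unramified case, the comparison of
$\Delta_!$ with $\Delta_*$ through a compactification of the diagonal is due to Drinfeld and
Gaitsgory, see \cite{Ga}.

\subsubsection{}\label{diagonal}
{\bf Theorem.} {\it The map $\Delta_!\omega\to\Delta_*\omega$ is an isomorphism, and
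$\Delta_*\omega[-d]$ is an irreducible holonomic module.}

\begin{proof}
We work on the whole stack $\Bun^e$. Let $\cN$ be the stack of triples $(E,E',u)$, where
$u:E\to E'$ is a nonzero map preserving the flags, taken up to a scalar. It is proper over
$\Bun\times\Bun$. The isomorphisms form an open substack $j:\Bun\to\cN$. For the first claim, it
suffices to show that $j_*\omega$ has zero $*$-stalk at every other point.

At such a point, $u$ has generic rank $r$ with $0<r<N$, since $\deg E=\deg E'$. Put $E_1=\ker u$
and $E_2=E/E_1$, with the induced flags. Suppose first that $E=E_1\oplus E_2$ as a parabolic
bundle. Then scaling $E_1$ fixes the triple and acts on the twisting with a non-integral weight.
So the stalk is zero.

In general, choose $y\in X^\circ$ at which $u$ has rank $r$. Let $\tilde\cN$ classify triples
together with a representative $u$ and formal trivializations of $E$ and $E'$ at $y$ in which
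$u=\operatorname{diag}(1_r,v)$ for some matrix $v$. The map
$(g,g',v)\mapsto g'\operatorname{diag}(1_r,v)\,g$ to the space of matrices is smooth. So
$\tilde\cN\to\cN$ is a limit of smooth maps, indexed by the order of jets.

Let $w$ be an $(N-r)\times r$ matrix of Laurent polynomials at $y$. Reglue $E$ and $E'$ by the
matrices
$$
\begin{pmatrix}1&0\\ w&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\ vw&1\end{pmatrix}.
$$
They are intertwined by $u$, so we obtain an automorphism of $\tilde\cN$. Each finite jet of the
result depends on a finite jet of the data. The automorphism preserves the locus of isomorphisms.
It changes nothing near $S$, so it also preserves the twisting and its trivialization. By smooth
base change, it preserves the inverse image of $j_*\omega$.

At our point $v=0$. The regluing fixes $E'$ and adds the class of $w$ to the class of $E$ as a
parabolic extension of $E_2$ by $E_1$. Every extension class comes from some $w$, because
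$X\setminus\{y\}$ is affine. So our stalk equals the stalk at a split extension, which is zero.

It remains to prove irreducibility. The stalks of $\Delta_!\omega[-d]$ vanish except at pairs
$(E,E)$ with $E$ indecomposable. For $E\in W_a$, the stalk is the compactly supported cohomology of
the affine space $\Aut E$, shifted by $d$. It is one-dimensional and lies in degree $2a-d$. These
pairs form a locus of dimension $\dim W_a-a$ in $\Bun\times\Bun$. By \eqref{small}, this dimension
is less than $d-2a$ for $a>0$. So the complex satisfies the strict support condition. By the first
claim, its Verdier dual is the same complex for the opposite twisting, and satisfies the condition
too. Hence it is the intersection complex of a local system of rank one on an irreducible support.
\end{proof}

\section{The equivalence and separation of variables}\label{sec proof}

\subsection{The inverse transform}
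Define $\Psi:D_\la(\Bun)\to D(\Conn)$ by
$$
\Psi(M)=R\Gamma_{\rm dR}(\Bun,\cA^\vee\otimes^!M)[2d] .
$$
By the proof of Lemma \ref{compact}, this functor commutes with colimits and with base change in
$\Conn$. The fiber of $\Psi(M)$ at $L$ is $\RHom(\cA_L,M)[2d]$.

\subsubsection{}\label{first}
{\bf Lemma.} {\it The functor $\Phi\Psi$ is isomorphic to the identity.}

\begin{proof}
Its kernel on $\Bun\times\Bun$ is
$$
\cT=R\Gamma(\Conn,\cA^\vee\boxtimes\cA)[2d],
$$
where the product is taken over $\cO_{\Conn}$. By Theorem \ref{finite}, this complex is coherent
and commutes with reduction. We compute the reduction by Theorem \ref{kernel}. The line bundles on
$\Conn$ cancel, and the splitting bundles come out of the direct image. What remains is the direct
image of $\cP^\vee\boxtimes\cP$. By Theorem \ref{arinkin}, the reduction of $\cT[-d]$ lies in degree
zero and is supported on the diagonal of $\Higgs$, with multiplicity one. By Lemma \ref{simple},
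$\cT[-d]$ is an irreducible holonomic module.

By adjunction,
$$
\Hom(\Delta_!\omega,\cT)=H^0_{\rm dR}(\Bun,\Delta^!\cT[-2d])=\Hom(\cA,\cA)\neq0 .
$$
By Theorem \ref{diagonal}, we get a nonzero map $\Delta_*\omega[-d]\to\cT[-d]$ between irreducible
modules. It is an isomorphism.
\end{proof}

The isomorphism of kernels persists over every algebraically closed extension of $\C$. We use the
next lemma over all such fields.

\subsubsection{}\label{unique}
{\bf Lemma.} {\it Let $L\in\Conn$. Let $M$ be an irreducible twisted module such that
$\He(M)\cong M'\boxtimes L$ for some $M'$. Then $\Psi(M)$ is the skyscraper sheaf $\cO_L$, and
$M\cong\cA_L$.}

\begin{proof}
Let $L'\neq L$ be a geometric point of $\Conn$, and let $\alpha:\cA_{L'}\to M[i]$ be a morphism. By
Theorem \ref{main}(ii) and the K\"unneth formula, $\He(\alpha)$ is a class in
$$
\RHom(\cA_{L'},M')\otimes\RHom_{D_{X^\circ}}(L',L).
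$$
Restriction to a point $x\in X^\circ$ maps the second factor to $\Hom(L'_x,L_x)$, which lies in degree
zero. This map vanishes on cohomology, since $L$ and $L'$ are non-isomorphic irreducible connections.
So the Hecke functor $\He_x$ at $x$ kills $\alpha$.

By the geometric Satake equivalence, the identity is a direct summand of the composition of $\He_x$
with the Hecke functor of the dual representation. Hence $\alpha=0$. Thus all fibers of $\Psi(M)$
outside $L$ vanish, and $\Psi(M)$ is supported at $L$.

Since $\cA$ is flat, $\Phi$ is exact on sheaves supported at $L$. It preserves their length, because
$\cA_L$ is irreducible. By Lemma \ref{first}, $\Phi\Psi(M)\cong M$ is irreducible. So $\Psi(M)$ is a
sheaf of length one.
\end{proof}

\subsubsection{}
{\it Proof of Theorem \ref{main}(i).}
Let $\cQ$ be the kernel of $\Psi\Phi$ on $\Conn\times\Conn$. The diagonal of $\Conn$ has codimension
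$2d$, and the determinant of its normal bundle is trivial. So the identity of $\cA$ defines a map
$\cO_\Delta\to\cQ$.

Restrict one variable to a geometric point $L$. We obtain the map $\cO_L\to\Psi(\cA_L)$ which
corresponds to the identity of $\cA_L$. It is nonzero, so it is an isomorphism by Lemma \ref{unique}.
Thus the cone of $\cO_\Delta\to\cQ$ has zero fibers at all field-valued points, and hence is zero.
Together with Lemma \ref{first}, this shows that $\Phi$ is an equivalence with inverse $\Psi$.

By Theorem \ref{finite}, $\Phi$ preserves bounded coherent complexes. By Lemma \ref{compact}, $\Psi$
takes bounded coherent complexes to compact objects of $D(\Conn)$. These are bounded and coherent.
\hfill$\square$

\subsection{The distinguished bundle}
In degree $e_0$, the map $h$ has the section $\Sigma=\{\cO_{C_b}\}$. Its points are the Higgs fields in
companion form on $\bigoplus_{i=0}^{N-1}K_X(S)^{-i}$. Their residues do not depend on $b$. So all points
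of $\Sigma$ have the same underlying parabolic bundle. Over $\C$, for a fixed $\nu$, we call this bundle
$E_0$. It is indecomposable. Let $\delta$ be the direct image of the trivial module of rank one on the
substack $B\Aut E_0\subset\Bun^{e_0}$.

\subsubsection{}
{\it Proof of Theorem \ref{main}(iii).}
Let $(E,\varphi)\in\Higgs$, with $E$ in the closure of $E_0$. Then $E$ has a nonzero section. It gives an
injection $\cO_{C_b}\to F$, which is an isomorphism because the degrees agree. So
$(E,\varphi)\in\Sigma$. This argument works over $\C$ and after reduction.

Over $\C$, it shows that all other points in the closure of $E_0$ are decomposable. Hence $\delta$ is an
irreducible module and coincides with the $!$-extension. After reduction, it shows that the $p$-support
of $\delta$ is $\Sigma$ and lies over the orbit of $E_0$. Near this orbit, $\delta$ is the direct image of
a connection of rank one on a smooth closed subvariety. So its reduction is a splitting bundle on the
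inverse image of $\Sigma$ in $\widetilde\Higgs$.

The complex $\cF=\Psi(\delta)$ is bounded and coherent. By Theorem \ref{finite}, the isomorphism
$\Phi(\cF)\cong\delta$ survives reduction. By Theorem \ref{kernel}, \'etale locally on $B$, the transform
with kernel $\cP$ takes a twist of $\cF$ by a line bundle to a line bundle on $\Sigma$. By Theorem
\ref{arinkin}, the reduction of $\cF$ is a shifted line bundle. Hence so is $\cF$. Twisting all $\cA^e$ by
this line bundle gives (iii), and preserves (i) and (ii). \hfill$\square$

\subsection{The Gaudin system}
\subsubsection{}
{\it Proof of Corollary \ref{cor}.}
(i) Up to a line bundle, $M_\emptyset$ is the zeroth homology of the Chevalley complex
$D_Y\otimes\Lambda^\bullet\g$, twisted by $\la$. After reduction, this is a complex of vector bundles of
length $\dim G$ on $T^*Y^{(1)}$. Its homology is supported on $\widetilde\Higgs$, which has codimension
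$\dim G$. By the acyclicity lemma, it resolves a Cohen--Macaulay sheaf.

The scheme $\Op_\emptyset$ is an affine space. As in Lemma \ref{opers}, the map
$h_p:\Op_\emptyset\to B$ is finite of degree $p^d$. As in Lemma \ref{generic}, the family $M_\emptyset$ has
$p$-support $\Higgs\times_B\Op_\emptyset$ and multiplicity one. A Cohen--Macaulay sheaf whose support is
equidimensional over a smooth base is flat over that base. So every derived fiber of $M_\emptyset$ is a
module of rank one. Hence $M_P$ is irreducible, and Theorem \ref{BD} gives
$\He(M_P)\cong M_P\boxtimes L$. By Lemma \ref{unique}, $M_P\cong\cA_L$.

(ii) By Theorem \ref{main}(ii), we have $\He^m(\cA_L)\cong\cA_L\boxtimes L^{\boxtimes m}$. Since $\Aut E_0$
is unipotent, the fiber of $\cA_L$ at $E_0$ is, up to a shift, $\RHom(\delta,\cA_L)$. By Theorem
\ref{main}(i) and (iii), this is a shift of $\RHom(\cO,\cO_L)=\C$.

(iii) In the same way,
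$$
R\Gamma(\Conn,\cO)=\RHom(\delta,\delta)=R\Gamma_{\rm dR}(B\Aut E_0)=\C. \eqno\square
$$

\end{document}
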